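\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Failure of Dispersive Decay for Large Classical Solutions of the Repulsive Vlasov-Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A collisionless plasma with a single species of charge is modeled by the repulsive Vlasov-Poisson system in $\R^3$. The density and field of every compactly supported classical solution have long been expected to decay like $t^{-3}$ and $t^{-2}$. We show that this is false. For each $\delta>0$ there is a nonnegative datum in $C^1_c(\R^6)$ whose solution satisfies $\|\rho(t)\|_\infty\geq ct^{-2}$ and $\|E(t)\|_\infty\geq ct^{-8/5-\delta}$ for all large $t$, and whose limiting velocity distribution is not square integrable. The solution contains a beam that is held together by infinitely many electrostatic lenses, each made of particles which left the beam earlier. These particles are put in place by self-consistent accelerators whose efficiency nearly reaches the limit set by conservation of energy.
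\end{abstract}

\section{Introduction}

A dilute gas of identical charged particles, moving slowly in comparison with light, is described by a distribution function $f(t,x,v)\geq0$ with $x,v\in\R^3$. Once the physical constants are normalized, $f$ satisfies the repulsive Vlasov-Poisson system
\begin{equation}\tag{VP}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad
E=\mcE[\rho]:=\frac1{4\pi}\int\frac{x-y}{|x-y|^3}\rho(t,y)\,dy,\qquad \rho=\int f\,dv.
\end{equation}
This is the classical limit of the relativistic Vlasov-Maxwell system. Every nonnegative datum in $C^1_c(\R^6)$ launches a unique global classical solution \cite{LP,Pf,Sch}.

Free transport gives the rates
\begin{equation}\label{rates}
\|\rho(t)\|_\infty\lesssim t^{-3},\qquad\|E(t)\|_\infty\lesssim t^{-2},
\end{equation}
and repulsion appears only to help the particles separate. Whether \eqref{rates} holds for data of arbitrary size is a long-standing question; see \cite{BCP,Cav,Pan}. Mattingly, Pankavich and Ben-Artzi \cite{MPB2} record the general expectation that it does, in the electromagnetic setting as well. They also show that neutral plasmas can decay at arbitrarily \emph{faster} polynomial rates \cite{MPB1,MPB2}. Here we show that the decay can be \emph{slower} than \eqref{rates}, even for one repulsive species.

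\subsection{Notation and Approach}
We call $\iint f$ the mass. We write $\Phi[\rho]=\rho*(4\pi|x|)^{-1}$, so that $\mcE=-\nabla\Phi$, and denote the H\"older seminorm by $[\,\cdot\,]_\alpha$. A function is \emph{transported} by a force $E$ if it is constant along the solutions of $\ddot X=E(t,X)$. The radial cutoff $\chi$ equals $1$ on the unit ball and vanishes outside the ball of radius $2$. The smooth monotone step $H$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

The system is invariant under rotations, Galilean transformations, time reversal, and the dilations $(t,x)\mapsto(\tau t,\ell x)$. A dilation multiplies the mass by $\ell^3/\tau^2$ and $f$ by $\tau/\ell^3$. We call a classical solution on $\R$ \emph{dispersive} if
$$\int_\R|t|\,\|\nabla E(t)\|_\infty\,dt<\infty.$$
Its particles then have limiting velocities as $t\to\pm\infty$, and we denote their distributions by $\mu^\pm$.

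The following count motivates the construction. A lens of aperture $L$ acting at time $t$ requires a mass of order $L^3/t^2$. If such lenses are available at all times, with $L=t^b$, they can hold together a beam of comparable mass. In that beam $f$ has size $t^{1-3b}$, which is bounded if $b\geq1/3$.

The lenses must come from the beam itself. Matter released at time $1$ reaches a distance $g$ at time $g$, where its relative velocities have size $1/g$. To stop part of it, we must accelerate that part to $g$ times the local thermal speed. Energy permits this for a fraction $g^{-2}$. The stopped matter then waits, and becomes a lens of aperture $g$ when $g^3/t^2=g^{-2}$. This gives $b=2/5$.

Several ingredients are borrowed. The lenses use alternating-gradient focusing \cite{CLS}. The acceleration of a small beam by a large one follows the two-beam principle of accelerator physics \cite{Ses}. Glass \cite{Gl} used auxiliary particles to generate a prescribed field in the control theory of \eqref{VP}. The estimates on nearly free flows go back to \cite{BD}.

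\subsection{Previous Results}
The rates \eqref{rates} hold for small data \cite{BD} and for spherically symmetric data \cite{Horst,PanR}. Small solutions exhibit modified scattering \cite{CK,IPWW}. Pankavich \cite{Pan} proved the following conditional result for data of any size. If $\|E(t)\|_\infty\lesssim t^{-p}$ for some $p>5/3$, then \eqref{rates} holds, the spatial average $\int f\,dx$ converges to a bounded function, and $f$ converges along modified characteristics.

For general data, Illner and Rein \cite{IR} and Perthame \cite{Per} proved $\|\rho(t)\|_{5/3}\lesssim t^{-3/5}$. Yang \cite{Yang} obtained $\|E(t)\|_\infty\lesssim t^{-1/6+\delta}$, and Wang \cite{Wang} recently showed that the velocity support stays bounded. In the opposite direction, the density and field can become arbitrarily large at a finite time \cite{BCP}. Those solutions are spherically symmetric, so they eventually obey \eqref{rates}.

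\subsection{Main Results}

\begin{theorem}\label{T1}
Let $\frac38<b<\frac25$. There is a nonnegative $f_0\in C^1_c(\R^6)$ whose solution of \eqref{VP} satisfies, for some $c,C>0$ and all $t\geq1$,
$$\int_{|x|\leq Ct^b}\rho(t,x)\,dx\geq ct^{3b-2}.$$
Consequently,
$$\|\rho(t)\|_\infty\gtrsim t^{-2}\qquad\text{and}\qquad\|E(t)\|_\infty\gtrsim t^{b-2}.$$
As $t\to\infty$, the spatial average $\int f(t,x,v)\,dx$ converges weakly to a measure that does not belong to $L^p$ for any $p>3(1-b)$. In particular, it is not in $L^2$.
\end{theorem}

\begin{remark}
Thus the decay hypothesis of \cite{Pan} cannot be removed. By a dilation, $f_0$ may be taken arbitrarily small in $L^1\cap L^\infty$.
\end{remark}

\begin{remark}
The datum belongs to the usual class for classical solutions. The construction does not give $C^2$ data, and we make no claim about smoother data or about the Vlasov-Maxwell system.
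\end{remark}

Theorem \ref{T1} rests on the next result. By conservation of energy, the exponent $2$ in (a) cannot be lowered.

\begin{theorem}\label{T2}
Let $0<\eps<\frac1{10}$. For all large $g$ there are $G\in[g^2,g^{C(\eps)}]$ and a dispersive solution of mass one such that $\mu^-$ is supported in $\{|v|\leq g^\eps\}$ and $\mu^+=\mu_p+\mu_s+\mu_f$, where
\begin{enumerate}[(a)]
\item the payload $\mu_p$ has mass at least $g^{-2-\eps}$ and is supported in $\{|v-ge_3|\leq1/g\}$;
\item the slow part $\mu_s$ is supported in $\{|v|\leq g^\eps\}$;
\item the fast part $\mu_f$ has mass at most $G^{-100}$ and is supported within distance $1$ of $\{|v|=G,\ v_3=0\}$.
\end{enumerate}
\end{theorem}

\subsection{Organization of the paper}
Section \ref{sec:lem} shows that many small copies of a dispersive solution act as an instantaneous collision that turns $\mu^-$ into $\mu^+$. Section \ref{sec:proof} uses this twice, first for Theorem \ref{T2} and then for Theorem \ref{T1}. The construction of the accelerating channel is deferred to Section \ref{sec:channel}. Standard facts are listed in the appendix.

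\section{Lemmas}\label{sec:lem}

\subsection{Preliminaries}

\begin{lemma}\label{Lfree}
Let two characteristics with difference $\xi$ remain in convex sets $\mcT(s)$ for $s$ between $t_0$ and $t$. Suppose that
$$\epsilon:=\left|\int_{t_0}^t|s-t_0|\sup_{\mcT(s)}|\nabla E|\,ds\right|\leq\frac1{10}.$$
If $\xi(t_0)=0$, then $|\xi(t)-(t-t_0)\dot\xi(t_0)|\leq2\epsilon|t-t_0||\dot\xi(t_0)|$. This implication remains true, with the same $\epsilon$, when $t$ and $t_0$ are exchanged. If $f$ is transported inside $\mcT$ and its spatial support at time $t_0$ has diameter at most $R$, then
$$\|\rho(t)\|_\infty\lesssim\|f\|_\infty R^3|t-t_0|^{-3}.$$
\end{lemma}

\begin{proof}
We have $|\ddot\xi|\leq\sup_{\mcT}|\nabla E|\,|\xi|$. Integrate twice from the zero of $\xi$ and estimate the supremum of $|\xi(s)|/|s-t_0|$, or of $|\xi(s)|/|s-t|$. In either case the kernel is bounded by the weight in $\epsilon$. By the exchanged statement, the velocities present at a point $(t,x)$ form a set of diameter $O(R/|t-t_0|)$.
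\end{proof}

\begin{lemma}\label{Ldisp}
Let $\varphi$ be dispersive. Its velocities converge uniformly as $t\to\pm\infty$. For large $|t|$, the profile $\varphi(t,p+tv,v)$ is supported in $|p|\lesssim\ln|t|$ and has $C^1$ norm $O(\ln^2|t|)$.
\end{lemma}

\begin{proof}
Lemma \ref{Lfree}, started at a large time, gives $\|\rho\|_\infty\lesssim|t|^{-3}$. Hence $\|E\|_\infty\lesssim t^{-2}$. The derivative of the flow is $O(|t|)$, so Lemma \ref{A1} gives $\|\nabla E\|_\infty\lesssim|t|^{-3}\ln|t|$. Now integrate $\dot p=-tE$, $\dot v=E$ and the linearization of these equations. The flow is symplectic, so the bound on its derivative also holds for its inverse.
\end{proof}

\subsection{Many small copies of a solution}
Fix a dispersive solution $\varphi$ of mass one. A parameter $\theta=(u,\beta,O)\in\R^3\times(0,\infty)\times SO(3)$ acts on velocities by $v\mapsto u+\beta Ov$. The symmetries provide a \emph{copy} of $\varphi$ with any given parameter, mass and space-time center.

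Let $T>0$, and let $\Pi$ be a compactly supported finite measure in $(y,\theta)$ whose $y$-marginal has bounded density. Assume that
\begin{equation}\label{nu}
\nu^\pm=\int\delta_y\otimes\theta_\#\mu^\pm\,d\Pi
\end{equation}
are Lipschitz functions. Let $0\leq f_a\in C^1_c$ have spatial support disjoint from that of $\Pi$. Suppose that $f^*$ solves \eqref{VP} with an additional force $F$ on each side of $T$, with
$$f^*(T\pm)=f_a+\nu^\pm.$$
Let $E^*$ be its own field. Let $F_N\to F$ locally uniformly, with $F_N$ locally bounded in $C^2_x$.

Let $\Pi_N$ be atomic measures converging to $\Pi$ in the transport distance $W_\infty$. We require their weights to lie in $[1/N,2/N]$ and their sites $y_i$ to be at mutual distance $\gtrsim N^{-1/3}$. Such measures exist because the marginal is bounded. Let $f_N$ solve \eqref{VP} with the additional force $F_N$. Its datum at time $T$ is $f_a$ plus one copy of $\varphi$ for each atom, centered at $(T,y_i)$.

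Fix $0<\gamma\leq\frac12$ and $0<\eta\leq\frac1{100}$. On the side $(T,\infty)$ put $s(t)=t-T$, and on the side $(0,T)$ put $s(t)=(T-t)t^\gamma$. We also allow the side $(-\infty,T)$ in place of $(0,T)$, with all weights defined by reflection about $T$. Set
$$\varpi=\min(t,|t-T|),\qquad D=(t+t^{-1})^\eta,\qquad
\|e\|_*=\int D\varpi\left(s^{-1}\|e\|_\infty+\|\nabla e\|_\infty\right)dt.$$

We make the following assumption on each side. There are $C_0,\epsilon_0>0$ such that, whenever $\|e\|_*\leq\epsilon_0$ and $N$ is large, the characteristics $X(t;y,v)$ of $F_N+E^*+e$ that start at time $T$ within $\epsilon_0$ of $\supp\nu^\pm$ satisfy
\begin{equation}\tag{S}\label{S}
\begin{gathered}
\frac{s}{C_0D}\leq\frac{|X(t;y,v)-X(t;y,v')|}{|v-v'|}\leq C_0Ds\qquad(|v-v'|\leq\epsilon_0),\\
\left|\frac{\partial X(t)}{\partial\dot X(t')}\right|\leq C_0D(t)\varpi(t')\frac{s(t)}{s(t')}\qquad(t'\text{ between }T\text{ and }t).
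\end{gathered}
\end{equation}
As part of \eqref{S}, we require $|\nabla^2F_N|\leq C_0D/(t^2s)$ on the segments joining such pairs. If $f_a\neq0$, we also assume that $F_N=0$, that both sides are infinite, and that $\int\varpi\|\nabla E^*\|_\infty dt<\infty$.

\begin{lemma}\label{Lcopies}
For every $\epsilon>0$ there is $R$ with the following property. For all large $N$, the solution $f_N$ exists on both sides of $T$. For $|t-T|\geq R/N$ its particles follow characteristics of $F_N+E^*+e_N$, where $\|e_N\|_*\leq\epsilon$. These characteristics start at time $T$ within $\epsilon$ of the corresponding particles of $f_a+\nu^\pm$. For $|t-T|\leq R/N$ the speeds are bounded independently of $N$.
\end{lemma}

\begin{proof}
We may assume $\epsilon<\epsilon_0/2$ and treat one side.

\textbf{Step 1:} The initial layer.

Magnify space and time by $N$. The copies then have mass of order one and lie at mutual distance $\gtrsim N^{2/3}$. Each is subject to an outside force of size $O(1/N)$ in $C^2$. By Lemma \ref{A2}, on every bounded interval of magnified time its flow converges in $C^1$ to that of an isolated copy.

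Take $R$ large. By Lemma \ref{Ldisp}, at $|t-T|=R/N$ the $i$th copy is a superposition of sheets $x=y_i+p/N+(t-T)v$. They carry densities $h_{i,p}(v)\,dv$ with
$$\int\|h_{i,p}\|_{C^1}\,dp\leq A/N,\qquad A=C\ln^5R.$$
The velocities are within $\epsilon$ of their limits. Let $E_N$ be the field of $f_N$. Put $e_N=E_N-E^*$ outside the layer. Inside it, put $e_N=-F_N-E^*$ near the particles, so that the sheets move freely there. Consider the largest interval on which the integral defining $\|e_N\|_*$ is at most $\epsilon$.

\textbf{Step 2:} Bounds on that interval.

Put $\alpha=\eta/5$ and $Y(t)=s^{-1}\sup[\nabla_vX(t)]_\alpha$, where the supremum is over all sheets and the seminorm uses $|v-v'|\leq\epsilon_0$. By \eqref{S}, the map $v\mapsto X$ has bounded multiplicity. The density of a sheet is the sum of $h/|\det\nabla_vX|$ over the preimages. Near $T$, at most $C(1+Ns^3)$ copies meet a ball of radius $s$. Therefore
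\begin{equation}\label{sheet}
\|\rho_N\|_\infty+s^\alpha[\rho_N]_\alpha\lesssim AD^5B(t)(1+Y),\qquad
B=\begin{cases}1+N^{-1}s^{-3},&|t-T|\leq T/2,\\ s^{-3},&\text{otherwise.}\end{cases}
\end{equation}
The part coming from $f_a$ also satisfies \eqref{sheet}. Near $T$ it is separated from the copies, and Lemma \ref{A2} applies. Afterwards its density is $O((1+s)^{-3})$ and its gradient is $O(1+s)$, as in Lemma \ref{Ldisp}.

Subtract the linearized equations along two characteristics of a sheet. Using \eqref{S}, \eqref{sheet} and $[\nabla E_N]_\alpha\lesssim[\rho_N]_\alpha$, we obtain
$$Y(t)\lesssim D(t)\int\varpi\left(D^3t'^{-2}+AD^7B(1+Y)\right)dt'.$$
The integral runs from the edge of the layer to $t$. The function $\varpi D^{30}s^{-3}$ is integrable at the far end of the side. Also,
$$\int_{R/N\leq|t-T|\leq\sigma}\varpi AB\,dt\lesssim A/R+A\sigma^2.$$
Gr\"onwall's inequality gives $Y\leq C(A)D^4$ everywhere. It gives $Y\lesssim1$, uniformly in $R$, for $|t-T|\leq\sigma$ with $\sigma=\sigma(A)$ small. On the latter interval, summation over the separated sites yields
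\begin{equation}\label{nearT}
\|E_N\|_\infty\lesssim A(1+N^{-1}s^{-2}),\qquad\|\nabla E_N\|_\infty\lesssim A(|\ln s|+N^{-1}s^{-3}).
\end{equation}
So this interval contributes $O(A/R+A\sigma)+o(1)$ to $\|e_N\|_*$. On the rest, \eqref{sheet} and Lemma \ref{A1} give a majorant that is integrable and independent of $N$.

\textbf{Step 3:} Convergence.

Along a subsequence, $E_N$ converges in $C^1_x$, locally uniformly in time away from $T$. The corresponding limit of $f_N$ is a solution with locally bounded density. To identify its trace at $T$, apply Step 1 with any $R'>R$. By \eqref{nearT}, velocities change by $O(A/R'+A\sigma')$ between $|t-T|=R'/N$ and $|t-T|=\sigma'$. Hence the trace is $f_a+\nu^\pm$, and the limit is $f^*$ by Lemma \ref{A3}.

Dominated convergence now gives $\|e_N\|_*\leq C(A/R+A\sigma)+o(1)$. This is less than $\epsilon$ if $R$ is large and then $\sigma$ is small. The interval is therefore the whole side.
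\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{sec:proof}

The next two lemmas are proved in Section \ref{sec:channel}. The first gives an efficient accelerator that solves the equations up to a very small error.

\begin{lemma}\label{Lchannel}
Fix $\eps\in(0,\frac1{10})$. There is $C_1$ such that the following holds with $\Gamma=g^{C_1}$, for every large $M$ and all sufficiently large $g$. There exist, independently of $M$,
\begin{itemize}
\item intervals $I=[t_-,t_+]\subset I'\subset[-\Gamma,\Gamma]$ with $g^{30}\leq t_+\leq-t_-\leq gt_+$,
\item a function $\tau:I'\to(0,\Gamma]$,
\item a force $E^\flat$ and a smooth $f^\flat\geq0$ transported by it.
\end{itemize}
Say that a potential $W$ has size $a$ if $|\tau^i\partial_t^i\partial_x^\beta W|\leq C_{i\beta}\,a\Gamma^{-|\beta|}$ on $I'\times B_\Gamma$, with constants independent of $g$. For each $W$ of size $a\leq\Gamma^{-2}$ there is a smooth $f^d\geq0$, transported on $I'$ by $\bar E=\mcE[\bar\rho]-\nabla W$, where $\bar f=f^d+f^\flat$. It has the following properties.
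\begin{enumerate}[(a)]
\item For $t\in I$, the difference $\bar E-E^\flat$ and its gradient are at most $g^{-M}$ on $\supp\rho^\flat$.
\item $\bar f$ is supported in $|x|,|v|\leq\Gamma/2$ and has mass at least one. Moreover, $\|\bar f\|_{C^2}\leq\Gamma$ and $|\tau^i\partial_t^i\bar\rho|\leq C_i\Gamma$. The density $\bar\rho_0$ chosen for $W=0$ satisfies $\|\bar\rho-\bar\rho_0\|_\infty\leq\Gamma^2(a+g^{-M})$.
\item Let $\int_I\|e\|_{C^1(B_\Gamma)}dt\leq\Gamma^{-3}$. On $I$, the flow of $\bar E+e$ has derivative at most $\Gamma$ along characteristics that meet $\supp\bar f$. Transport $\bar f(t_-)$ by this flow, and call the result $f$. At $t_-$ all speeds are at most $g^\eps/2$. At $t_+$ the particles of $f^d$ have speed at most $2$, and those of $f^\flat$ have velocity within $1/(2g)$ of $ge_3$. The latter carry at least the fraction $2g^{-2-\eps}$ of the mass.
\item Suppose that this $f$ is transported beyond either end of $I$ by a force satisfying
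\begin{equation}\label{ends}
\|E(t)\|_\infty\leq|t|^{-3/2},\qquad\|\nabla E(t)\|_\infty\leq|t|^{-5/2}.
\end{equation}
Then $\mcE[\rho]$ satisfies \eqref{ends} there, endpoint included, with an extra factor $\frac14$.
\end{enumerate}
\end{lemma}

The second gives an inefficient accelerator that solves the equations exactly.

\begin{lemma}\label{Lcrude}
There is an absolute integer $C_*$ with the following property. For all large $G$ there is a dispersive solution of mass one with $\supp\mu^-\subset B_1$. A part of $\mu^+$ of mass at least $G^{-C_*}$ lies within $G^{-1/2}$ of $Ge_3$, and the rest lies in $B_1$.
\end{lemma}

\subsection{Proof of Theorem \ref{T2}}
The approximate solution of Lemma \ref{Lchannel} may be unstable. We cancel the field of its deviation with very weak and very fast beams, supplied by Lemma \ref{Lcrude}. Put
$$\Lambda=\Gamma^{c_1},\qquad G=\Lambda^{c_2},\qquad d=G^{-c_3},\qquad n=C_*+3,$$
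where $c_1\ll c_2\ll c_3$ are large, and take $M$ with $g^{-M}\leq d^2$. The exponents $C$ below do not depend on the $c_i$ or on $M$.

\textbf{Step 1:} The sources.

For each $k\in\Gamma^{-1}\mathbb Z^3$ with $0<|k|\leq\Lambda$, choose a unit vector $\omega_k$ orthogonal to $k$ and to $e_3$. Let $x'$ be the component of $x$ orthogonal to $\omega_k$, and let $\Delta'$ be the Laplacian in $x'$. Suppose that $a_k(t)$ is supported in $[t_-+\Lambda^{-1},2\Gamma]$ and that $|\partial_t^ia_k|\leq C_i\Lambda^{i+1}d$. Define
\begin{gather*}
\psi_k=|k|^{-2n}\operatorname{Re}\left(a_k(t-\omega_k\cdot x/G)e^{ik\cdot x}\right)\chi(x'/\Gamma),\qquad
\sigma_k=\Delta(-\Delta')^n\psi_k,\\
b_k=\Lambda^4d\,\chi\Big(\frac{x'}{2\Gamma}\Big)\chi\Big(\frac{\omega_k\cdot x-Gt}{4G\Gamma}\Big).
\end{gather*}
These are functions of $x-Gt\omega_k$. On $B_\Gamma$ we have
\begin{equation}\label{signal}
\Phi[\sigma_k]=-\operatorname{Re}\left(a_k(t-\omega_k\cdot x/G)e^{ik\cdot x}\right).
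\end{equation}
The function
$$r_k(y)=b_k(t_-,y)H(-\omega_k\cdot y/\sqrt G)+\sigma_k(t_-,y)$$
is nonnegative and is supported in $|y|\geq\sqrt G$.

Let $\Pi$ describe, for each $k$, copies of the solution of Lemma \ref{Lcrude}, rotated so that $e_3$ becomes $\omega_k$. Boost them by a smoothly distributed velocity of size at most $G^{-1/2}$. Choose their spatial density so that the emitted beam has density $r_k$. Then $\nu^\pm$ in \eqref{nu} are smooth, with $C^1$ norm and mass at most $G^Cd$. The function $\nu^+$ consists of the beams and of slow debris.

Let $W$ be the sum of $\sum_k\Phi[b_k]$ and the potential of the debris that is obtained when all $a_k=0$, transported on $I'$ by $\mcE[\bar\rho_0]$. This debris stays in $|x|\geq\sqrt G/2$. By Lemma \ref{Lchannel}(b), $W$ has size $G^Cd$. From now on $\bar f$ is the function associated with this $W$.

\textbf{Step 2:} The feedback map.

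Let $e\in C(I;C^1(\overline{B_\Gamma}))$ satisfy $\int_I\|e\|_{C^1}dt\leq d$, and let $f$ be as in Lemma \ref{Lchannel}(c). Duhamel's formula gives $\|f-\bar f\|_{C^1}\leq\Gamma^Cd$. Put $U=\Phi[\rho-\bar\rho]$. Then $\nabla U$ is bounded by $\Gamma^Cd$ in $C^{1,1/2}_x$, and it vanishes at $t_-$. By the continuity equation it is Lipschitz in time, with constant $\Gamma^Cd$.

Extend $U$ by constants in time, delay it by $2/\Lambda$, and cut it off outside $|t|,|x|\leq2\Gamma$. Then smooth it at scale $1/\Lambda$ in time and in its spatial Fourier series. This produces coefficients $a_k$ as in Step 1, linear in $U$, with
\begin{equation}\label{trunc}
\Big\|\nabla U-\nabla\sum_k\operatorname{Re}(a_k(t)e^{ik\cdot x})\Big\|_{C^1(B_\Gamma)}\leq\Gamma^C\Lambda^{-1/4}d\qquad(t\in I).
\end{equation}
Let $f^{\rm aux}$ solve \eqref{VP} on $I$ with the additional force $\mcE[\rho]$ and datum $\nu^+$. Define
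$$e'=\mcE[\rho]+\mcE[\rho^{\rm aux}]-\bar E=-\nabla U+\mcE[\rho^{\rm aux}]+\nabla W.$$
We estimate $e'$ in $L^1(I;C^1(B_\Gamma))$. Besides \eqref{trunc} there are five errors.
\begin{enumerate}[(i)]
\item The action of $f^{\rm aux}$ on itself changes its field by at most $G^Cd^2$.
\item A beam particle crosses $B_{2\Gamma}$ in time $O(\Gamma/G)$. For each initial velocity, the map $y\mapsto X(t)$ therefore differs from $y+G(t-t_-)\omega_k$ by at most $\Gamma^CG^{-1/2}$ in $C^{1,1/2}$. Replacing the beams by rigid translates, and dropping $\omega_k\cdot x/G$ in \eqref{signal}, costs $\Lambda^CG^{-1/2}d$.
\item The part of $b_k$ removed by $H$ has line density at most $\Lambda^Cd$. It lies at distance at least $G(t-t_-)-3\sqrt G$ from $B_\Gamma$. It also costs $\Lambda^CG^{-1/2}d$.
\item The debris used to define $W$ is now transported by $\mcE[\rho]$ instead of $\mcE[\bar\rho_0]$. This costs $G^Cd^2$.
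\item The debris associated with $\sigma_k$ produces a field $\int\sigma_k(t_-,y)\mathcal G(t,x,y)\,dy$. Here $\mathcal G$ is the Coulomb kernel integrated over the slow characteristics from $y$. These stay at distance $\gtrsim\sqrt G$ from $\supp\rho$, so $\|\partial_y^\beta\mathcal G\|_{C^1_x}\lesssim G^{C_*-|\beta|/2}$. Integration by parts bounds the contribution by $\Lambda^CG^{C_*+1-n}d$.
\end{enumerate}
Thus $\int_I\|e'\|_{C^1}dt\leq d$. The map $e\mapsto e'$ is continuous. Its image is bounded in $C^{1,1/2}_x$ and equicontinuous in time. Schauder's theorem gives a fixed point, for which $f^*=f+f^{\rm aux}$ solves \eqref{VP} on $I$.

\textbf{Step 3:} Conclusion.

Continue $f^*$ beyond $t_+$. For $t<t_-$, let $f^*$ be the solution with datum $\bar f(t_-)+\nu^-$. As long as \eqref{ends} holds, Lemma \ref{Lfree} applies from time $t_-$ to each beam, to each cloud of debris, and to $\nu^-$. Indeed, $I$ contributes at most $\Gamma^C/G$ to the integral in that lemma, and the remaining times contribute $O(gt_+^{-1/2})$. The auxiliary particles therefore have density at most $G^Cd\,|t|^{-3}$ outside $I$. Lemmas \ref{Lchannel}(d) and \ref{A1} improve \eqref{ends}, so it holds for all $t\notin I$.

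The same use of Lemma \ref{Lfree} verifies \eqref{S}. After a translation of time, Lemma \ref{Lcopies} applies at $t_-$ with $f_a=\bar f(t_-)$. It gives a dispersive solution whose limiting velocities are as close as we wish to those of $f^*$. Outside $I$ the velocities of $f^*$ change by at most $2t_+^{-1/2}$. The payload comes from $f^\flat$, and the fast part comes from the beams. A dilation with $\ell=\tau$ normalizes the mass. \qed

\subsection{Proof of Theorem \ref{T1}}
Choose $\gamma\in(b,\frac12)$ and small $\eta,\eps>0$ with
\begin{equation}\label{exps}
4b+\gamma>2+\eta,\qquad3b+\frac{2+\eps}{1-\eps}\,b<2.
\end{equation}
Let $m$ be a large integer, and then let $\lambda$ be large. Implicit constants may depend on $m$, but the exponents in $\lambda^C$ do not. Put
$$t_k=\lambda^k,\qquad L_k=\lambda^{kb},\qquad K=\lambda^{100},\qquad\fa=\lambda^{\gamma-1},\qquad g^{1-\eps}=\lambda^3KL_m.$$
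The \emph{units of period $k$} are those in which $t_k=L_k=1$. Let $\varphi$ be the solution of Theorem \ref{T2}.

\textbf{Step 1:} The lenses.

Free transport carries the plane $v=\fa x$ at time $2$ of one period to the plane $v=a_0x$ at time $1$ of the next. Here $a_0=\lambda\fa/(1+\fa(\lambda-2))$ tends to $1$ as $\lambda\to\infty$. At time $1$ apply the kick $v\mapsto v+Q_1x$ with $Q_1=\operatorname{diag}(q,-q,0)$. The slopes become $(a_1,a_2,a_3)=(a_0+q,a_0-q,a_0)$, and at time $2$ they are $a_i/(1+a_i)$.

For $a_0=1$ the sum of the last three numbers is $\frac52-\frac4{4-q^2}$. We may therefore choose $q$ near $\sqrt{12/5}$ so that the sum is $3\fa$. A second bounded, traceless, diagonal kick $Q_2$ then restores the plane $v=\fa x$.

We realize these kicks with particles. Take $m+1$ disjoint closed caps within $5^\circ$ of $e_3$, and label them periodically as $\Omega_k$, $k\in\mathbb Z$. The lens of period $i$ uses $\Omega=\Omega_{i-m}$.

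Let $P_u$ be the orthogonal projection of traceless symmetric matrices onto those which annihilate $u$. A positive smooth average of $P_u$ over an open set of directions is invertible. Indeed, a matrix in its kernel is scalar on $u^\perp$ for all these $u$, and hence is zero. So $Q_\nu$ is an average of traceless matrices $Q_{\nu,u}$ on $u^\perp$, with $u\in-[1,2]\Omega$.

On $u^\perp$ take the density $\Delta(\frac12\chi(\xi/3)\,\xi\cdot Q_{\nu,u}\xi)$. Add a radial density supported in $2<|\xi|<7$ that makes the sum nonnegative. Its planar Coulomb field is $Q_{\nu,u}\xi$ for $|\xi|\leq2$. The time-integrated field of a uniformly moving charge is its planar field divided by its speed. We thus obtain $0\leq h_\nu\in C_c^\infty$ such that the free \emph{bunch}
$$K^{-2}h_\nu(x-(t-t_p)v,\,v/K)$$
has time-integrated field $Q_\nu x$ on $|x|\leq1$. Its particles stay at distance at least $2$ from the origin.

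The \emph{lens} $f^L$ is the sum over $\nu=1,2$ of smooth averages of these bunches over $|t_p-\nu|\leq K^{-1/2}$. Its mass is of order $K$. We call the intervals $|t-\nu|\leq K^{-1/4}$ the \emph{windows}. Let $w_n(t,x)$ be the corresponding average of $K(1+|x|+K|t-t_p|)^{-n}$. Direct integration along a curve $x(t)$ gives
\begin{equation}\label{w}
\begin{aligned}
&\textstyle\int(w_2+tw_3)\,dt\lesssim K^{-1/2}\ln K&&\text{if }|x(t)|\gtrsim K|t-t_0|\text{ for some }t_0,\\
&\textstyle\int(\varrho^{-1}w_2+tw_3)\,dt\lesssim\varrho^{-2}&&\text{if }|x(t)|\gtrsim\varrho t,\ \varrho\geq1,\\
&\textstyle\int(w_2+tw_3)\,dt\lesssim K^{-3/4}&&\text{over the complement of the windows},\\
&w_n\lesssim K^{1-n}(1+t)^{-n}&&\text{if }|x|\gtrsim K\text{ or }t\notin[\tfrac12,3].
\end{aligned}
\end{equation}

\textbf{Step 2:} The trap.

The \emph{aperture} of a period is $|x|\leq1$ during the windows and $|x|\leq\lambda$ at the other times in $[\frac12,\frac\lambda2]$. Call a force \emph{trapping} if, in every period under consideration, it is within $K^{-1/4}$ of the field of $f^L$ in $L^1_tC^1_x$ on the aperture.

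Describe a particle by $x$ and $\zeta=v-\fa x$ at time $2$, extrapolating freely from the end of the second window. For the ideal kicks, the map to the preceding period, in the units of that period, is linear and has the form
\begin{equation}\label{map}
x'=\lambda^{b-\gamma}A_1x+O(\lambda^b|\zeta|),\qquad\zeta'=\lambda^{b+\gamma-1}A_2\zeta.
\end{equation}
Here $A_1,A_2$ and their inverses are bounded. To see this, measure $\zeta$ from the moving invariant plane. A kick does not change it. A drift of length $\sigma$ from slope $a$ sends $(x,\zeta)$ to $((1+a\sigma)x+\sigma\zeta,\ \zeta/(1+a\sigma))$.

The field of $f^L$ is bounded in $L^1_tC^2_x$ on the aperture, and the windows are short. So for a trapping force the map is within $K^{-1/5}$ of \eqref{map} in $C^1$. Use the norm $|x|+\lambda^{1/2}|\zeta|$ and the cone $\mathcal C=\{\lambda^{1/2}|\zeta|\leq|x|\}$. For states of norm at most a small constant $c_0$ in period $0$, we conclude the following.
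\begin{enumerate}[(T1)]
\item The backward orbit remains in the apertures. It satisfies $|x|\leq\frac12$ from time $1$ to the end of the second window. For $t_i\leq t\leq t_{i+1}$ with $i<0$, it satisfies $|x|\leq Cc_0\lambda^{b-\gamma}L_i(1+\fa t/t_i)$.
\item Each backward step multiplies the norm of a difference by at most $C\lambda^{b-\gamma}$. It maps $\mathcal C$ strictly into itself, and on $\mathcal C$ it multiplies the norm by at least $c\lambda^{b-\gamma}$. A unit difference in $\mathcal C$ therefore has spatial size between $\lambda^{-1}t^{\gamma+\eta/10}$ and $\lambda t^{\gamma-\eta/10}$ for $t\leq2$.
\item Each forward step has derivative at most $C\lambda^{1-b-\gamma}$.
\end{enumerate}

\textbf{Step 3:} The generations.

The solution will be a sum of generations $k\geq-m$. We describe generation $0$. The others have the same description in their own units, with their own caps.

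Define $T$ by $1+\fa(T-2)=10KL_m/c_0$, so that $2\ll T\ll t_m$. The generation is released in period $0$ and passes through copies of $\varphi$ at time $T$. Its payload is the lens of period $m$. This determines its mass $\kappa$, and
$$\kappa\lesssim K\lambda^{m(3b-2)}g^{2+\eps}.$$
By \eqref{exps}, $\kappa$ is smaller than any prescribed power $\lambda^{-C}$ once $m$ is large. The generation will occupy the following regions.
\begin{itemize}
\item Up to the end of the second window it is \emph{nested}, and lies in the region given by (T1).
\item Afterwards its \emph{slow part} lies in the cone over a slight enlargement of $\Omega_0$, with $|x|\sim1+\fa t$.
\item For $t\geq T$ its \emph{payload} has spatial density within $W_\infty$-distance $K^{-1/3}\max(1,t)$ of that of the lens of period $m$. This distance is measured in the units of period $m$.
\item For $t\geq T$ its \emph{fast part} lies on rays $y+(t-T)v$. Here $y$ is in the slow region at time $T$, $|v|\sim\fa G/g$, and $v$ is within $20^\circ$ of the plane $v_3=0$.
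\end{itemize}
For periods $i<0$ we insert artificial payloads, labeled $i-m$. These are the densities of $f^L$, cut off in time to twice the windows. They vanish for $t\geq\frac12$.

If $x$ and $x'$ belong at the same time to different generations, and are not both nested, then
\begin{equation}\label{sep}
|x-x'|\gtrsim|x|+|x'|.
\end{equation}
We check the cases.
\begin{itemize}
\item Two slow parts, two fast parts, or a slow part and a nested generation have radii in a ratio $\gtrsim\lambda^{\gamma-b}$.
\item A payload approaches the nested region only during its windows. Then it has $|x|\geq\frac32$, nested particles have $|x|\leq\frac12$, and slow parts have $|x|\gtrsim\lambda^{\gamma-b}$. Away from the origin it lies near its double cone.
\item A slow part that uses the same cap as payload $j$ is either older, and already much farther out, or has index at least $j+m+1$. In the latter case it is released after the payload has crossed to $x_3<0$.
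\item Two payloads are on opposite sides of the origin or have radii in a ratio $\gtrsim\lambda^b$.
\item When a fast part is created, no other generation in $x_3>0$ has a comparable radius. Since $G\gg g$, it leaves all the cones before the slow parts and payloads move appreciably.
\end{itemize}

We set up a fixed point problem. For each $k\geq-m$, the unknowns are the spatial measures of these parts and a field $E_k$. The measures have the prescribed masses, lie in the prescribed regions, and are Lipschitz in time with speed at most $C(g)(1+1/t)$. In its own units the field satisfies, for $n=0,1$,
\begin{equation}\label{ball}
|\nabla^nE_k|\leq\kappa^{1/2}\min\left(t^{-(2+n)\gamma-4\eta},\,t^{-2-n}\ln(2+t)\right)+\mathbf 1_{t\geq T}K^{1/20}\ln(2+t)\,w^{(m)}_{2+n}.
\end{equation}
Here $w^{(m)}$ is $w$ rescaled to period $m$. We also require $[\nabla E_k]_{1/2}$ and $|\partial_tE_k|$ to be at most $(G(t+1/t))^{C}$, for a large constant $C$. These conditions define a convex set $\mathcal K$. It is compact for locally uniform convergence of each component.

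Put $d_j(t)=\lambda^{-2}L_j\min(1,t/t_j)^{\gamma+\eta}$. Let $F_k$ be the sum over $j\neq k$ of the fields of generation $j$. In the term $j$, we smoothly cut off the Coulomb kernel at distances below $\max(d_j,d_k)$.

We estimate $F=F_0+E_0$. In its own units, the non-payload mass of generation $j$ contributes at most $C\kappa(d_j+\operatorname{dist})^{-2-n}$ to $|\nabla^nF|$, where $\operatorname{dist}$ is the distance to its region. In particular, a generation that is $i$ periods from release contributes at most $\kappa\lambda^{C-i(2-3\gamma-3\eta)}$ on the current aperture. Released generations recede linearly in time. By \eqref{sep} these contributions sum geometrically. Together with the first term of \eqref{ball}, they add at most $\kappa^{1/2}\lambda^C$ to each of the bounds below.

By \eqref{sep}, the payload of another generation contributes at most $Cw_{2+n}$, in the units of its lens. On the aperture, its field differs from that of $f^L$ by $O(\lambda K^{-1/3})$ in $L^1_tC^1_x$. Hence $F$ is trapping while generation $0$ is nested.

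For the slow and fast regions, apply \eqref{w} to the lens of period $i\geq1$ with $\varrho=\fa t_i/L_i\geq\lambda^{\gamma-b}$. Use its last two lines for $i\leq0$. This gives, in the units of period $0$,
\begin{equation}\label{slow}
\int t|\nabla F|\,dt+\fa^{-1}\int(|F|+|\nabla F|)\,dt\lesssim\lambda^{2(b-\gamma)}.
\end{equation}
For each bunch of the payload, the first line of \eqref{w} controls the last term of \eqref{ball}. The other lines control the other lenses. Thus, in the units of period $m$,
\begin{equation}\label{pay}
\int\left(\min(t,1)|F|+t|\nabla F|\right)dt\lesssim K^{-2/5}.
\end{equation}
The integrands may be taken as suprema over the slow cone, over the fast region, and over the convex hull of the bunch, respectively.

\textbf{Step 4:} The averaged dynamics of one generation.

A particle of the free lens of period $m$ is labeled by $t_p$, its position $y$ at time $T$, and its position $x_p$ at time $t_p$. By \eqref{pay} and a contraction argument, a characteristic of $F$ joins $(T,y)$ to $(t_p,x_p)$. In the units of period $m$, it stays within $CK^{-2/5}\max(1,t)$ of the free line. Call its velocity at time $T$, in the units of period $0$, $v_P$. Then $|v_P|\ll\fa$.

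By \eqref{slow}, the characteristic with state $(x_0,0)$ in period $0$ reaches $(1+\fa(T-2))(x_0+o(1))$ at time $T$. The error is small in $C^1$. So one such characteristic, with $c_0/11\leq|x_0|\leq c_0/2$, arrives at $y$. Call its velocity there $u_*(y)$.

Let $u',u''$ be independent and smoothly distributed in the unit ball. Put
$$u=u_*(y)+\fa g^{\eps-1}u',\qquad\beta=|v_P-u|/g\sim\fa/g.$$
Choose $O$ smoothly so that $u+\beta O(ge_3)=v_P$, and set $\theta=(u+\fa g^{-2}u'',\beta,O)$. Give the labels the distribution of the free lens, normalized to mass $\kappa$. This defines $\Pi$. Its $y$-marginal is bounded and does not depend on $F$, while $\theta$ depends continuously on $F$. Averaging over $u''$ makes $\nu^\pm$ Lipschitz, with norm at most $G^C$.

Transport $\nu^-$ backward and $\nu^+$ forward by $F$. We check the regions and bound the densities.

The velocities of $\nu^-$, and of the slow part of $\nu^+$, are within $C\fa g^{\eps-1}$ of $u_*$. Since $T\fa g^{\eps-1}\lesssim\lambda^{-3}$, these particles trace back to states within $O(\lambda^{-3})$ of $(x_0,0)$. So \eqref{slow} and (T1) keep them in their regions. Averaging over $u'$ bounds their distribution by $C\kappa(KL_m\fa g^{\eps-1})^{-3}\leq\kappa\lambda^C$. Use Lemma \ref{Lfree} for $t\geq2$, and (T2) on each plane $\zeta=\text{const}$ for $t\leq2$. Their density is then at most
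$$\kappa\lambda^C\min(t^{-3\gamma-\eta},t^{-3}).$$
The fast part obeys the same bound. To see this, split its velocities into short arcs and use Lemma \ref{Lfree} with the factor $G^{-100}$.

The velocity of a payload particle differs from $v_P$ by $O(\fa g^{-2})$. Since $b>\frac13$, we have $\fa g^{-2}t_m\leq L_m/K$ for large $m$. So the payload satisfies its constraint with room to spare. Now use the units of period $m$. Lemma \ref{Lfree} gives $\partial v_P/\partial x_p=(I+o(1))/(t_p-T)$, so the distribution of each bunch is $O(K^{-2})$. At time $t_p$ the bunch has diameter $O(1)$ and speeds $O(K)$. By Lemma \ref{Lfree} again, its density is $O(K(1+K|t-t_p|)^{-3})$. It is supported in $|x|\lesssim1+K|t-t_p|$.

The Lipschitz norms of these densities are at most $(G(t+1/t))^C$. This uses only the bounds on $\nabla F$. By Lemma \ref{A1}, their total field $E_0'$ satisfies \eqref{ball} and the accompanying regularity bounds. Denote the resulting measures by $\rho_0'$. We have defined a continuous map $(\rho_k,E_k)_k\mapsto(\rho_k',E_k')_k$ of $\mathcal K$ into itself.

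\textbf{Step 5:} The exact dynamics and the fixed point.

For each $N$, discretize the labels as required in Lemma \ref{Lcopies}, independently of $F$. Let $f_k^N$ solve \eqref{VP} with the additional force $F_k$, starting from the corresponding copies of $\varphi$. Fix a metric for locally uniform convergence of fields, in the units of the generation.

We claim that there are $N$ and $\delta>0$, independent of $k$ and of the point of $\mathcal K$, with the following property. If $E_k'$ is within $\delta$ of $E_k$, then $f_k^N$ exists for all $t>0$ and its parts satisfy the constraints of Step 3. Moreover, outside the initial layer its field differs from one obeying \eqref{ball} by an error which is as small as we prescribe in $\|\cdot\|_*$.

Otherwise, take counterexamples with $N\to\infty$ and $\delta\to0$, and rescale them to generation $0$. Along a subsequence the external forces and the fields $E_k$ converge locally uniformly. In the limit $E'=E$, so Step 4 gives a self-consistent $f^*$ as in Section \ref{sec:lem}, with $f_a=0$.

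We verify \eqref{S}. For $t\geq2$ it follows from \eqref{slow}, \eqref{pay} and Lemma \ref{Lfree}. Two nearby incoming characteristics that meet at time $T$ differ in period $0$ by a vector with $|\zeta|\lesssim\fa|x|$. This vector lies in $\mathcal C$, so (T2) gives \eqref{S} for $t\leq2$. The bound on second derivatives follows from \eqref{sep} and the cutoff in the kernel. All these estimates survive perturbations that are small in $\|\cdot\|_*$.

Lemma \ref{Lcopies} therefore applies. The aiming in Step 4 involves only the compact interval $[2,3t_m]$, on which the forces converge. All constraints were met there with room to spare, and (T1), \eqref{slow} and \eqref{pay} propagate them to the remaining times. This is a contradiction, and the claim follows.

Fix this $N$. Let $\vartheta_k\in[0,1]$ be a continuous function of the distance from $E_k'$ to $E_k$, equal to $1$ at distance $0$ and to $0$ beyond $\delta/2$. The map
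$$(\rho_k,E_k)_k\mapsto\left(\vartheta_k\rho_k^N+(1-\vartheta_k)\rho_k',\ E_k'\right)_k$$
is continuous from $\mathcal K$ to itself. By the Schauder-Tychonoff theorem it has a fixed point. There $\vartheta_k=1$, so $\rho_k$ is the density of $f_k:=f_k^N$.

\textbf{Step 6:} Removal of the cutoff.

By \eqref{sep}, the cutoff can be active only between two nested generations. After rescaling, call them $0$ and $j>0$. Take one particle from each. In period $0$ the first has $|x|\gtrsim1$ and $|\zeta|\lesssim\lambda^{-3}$. The second has norm $O(\lambda^{b-\gamma})$. Their difference is therefore in $\mathcal C$ and has norm $\gtrsim1$.

The generations with negative index exert the same trapping force field on both particles. The generations with nonnegative index exert a force of size at most $\kappa^{1/2}\lambda^Ct^{-2\gamma-4\eta}$, apart from the small errors of Step 5. In each period, these terms displace the particles by much less than $K^{-1}t^{\gamma+\eta}$. Hence the induction in (T2) is unaffected. The distance between the particles stays above $c\lambda^{-1}t^{\gamma+\eta/10}$, which exceeds $\max(d_0,d_j)$.

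So the cutoff is never active. For $t\geq\frac12$, every $f_k$ is transported by the Coulomb field of $f=\sum_{k\geq-m}f_k$.

\textbf{Step 7:} Regularity and lower bounds.

In its own units, the $C^1$ norm of $f_k$ at release is bounded independently of $k$. This holds because $N$ is fixed and the data and forces range over a compact family. Passing to the original units multiplies $f_k$ by $\lambda^{k(1-3b)}$. By (T3), on any compact interval of times $t\geq3$,
$$\|f_k(t)\|_{C^1}\lesssim\lambda^{k(1-3b)}\left(C\lambda^{1-b-\gamma}\right)^k\leq\lambda^{k(2-4b-\gamma+\eta)}.$$
This is summable by \eqref{exps}. By (T1) and (T2), the supports are uniformly bounded in phase space. Thus $f$ is a classical solution of \eqref{VP} for $t\geq3$, and we take $f_0=f(3)$.

For $t_{k-1}\leq t\leq t_k$, generation $k$ has mass $\kappa t_k^{3b-2}$ and lies in $|x|\leq t_k^b$. This proves the first assertion and the bound on $\rho$. Gauss's law gives the bound on $E$.

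By \eqref{slow} and \eqref{pay}, every particle has a limiting velocity. Apart from its fast part, generation $k$ has limiting speeds $O(t_k^{b-1})$. The limiting measure therefore gives mass $\gtrsim r^{3-1/(1-b)}$ to $B_r$ for small $r$. A function in $L^p$ would give mass $O(r^{3-3/p})$. This excludes $p>3(1-b)$. \qed

\section{The accelerating channel}\label{sec:channel}

We now prove Lemmas \ref{Lchannel} and \ref{Lcrude}. The notation is independent of that in the proof of Theorem \ref{T1}. Constants may depend on the number of derivatives, but not on $g$.

\subsection*{Sketch of the proof.}
The payload is a thin needle moving along the $x_3$-axis. Bursts of slow particles cross the axis as it passes. They supply a quadrupole that confines it and a traveling potential that accelerates it. The needle is so long that, seen from a fixed point, it varies slowly compared with the time in which a slow particle crosses it. For this reason the slow particles can reproduce any small smooth potential on the needle, to any order.

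\subsection{The prescribed motion}
Write $x=(x_\perp,z)$. Put
$$S=g^{\eps/30},\qquad V_0=S^{12},\qquad\phi_0=S^{-10},\qquad n=g^2S^{14},$$
$$V(z)=V_0+(g-V_0)H(z/n),\qquad L=(1+z^2/n^2)^{1/2},\qquad R=L/V,\qquad\phi=\phi_0/L.$$
Let $\dot Z=V(Z)$ with $Z(0)=0$. We also regard $V,L,R,\phi$ as functions of $t$ through $z=Z(t)$, so that $R\partial_t=L\partial_z$. All their derivatives with respect to this operator have relative size $O(g/n)$, and $O(1/n)$ where $|z|\geq2n$.

Let $s_3=L/S$ and $\dot\vartheta=\sqrt\phi/R$. As long as $n\sqrt\phi$ exceeds a large constant, define
$$s_{1,2}=RS^{-2}\exp\left(\pm\cos\vartheta-\tfrac18\cos2\vartheta\right).$$
Up to a small relative error,
$$\frac{\ddot s_1}{s_1}+\frac{\ddot s_2}{s_2}=\frac\phi{R^2}\left(1+\tfrac18\sin^22\vartheta\right).$$
At each end of this range choose a time $t_1$ with $\vartheta\in\pi\mathbb Z$. There $\dot s_i/s_i=(1+o(1))/t_1$ and $\phi/R^2\sim t_1^{-2}$. Over a small fixed fraction of $|t_1|$, interpolate $\ddot s_i/s_i$ smoothly to $\phi/R^2$. From then on, solve $\ddot s_i=\phi R^{-2}s_i$. The solutions increase with $|t|$, and the coefficient decays like $|t|^{-3}$. So $s_{1,2}\sim RS^{-2}$ for all $t$.

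Put $\iota=g^{-10}$ and $k_i=\ddot s_i/s_i-\iota^2/s_i^4$. For $i=1,2$ we then have
\begin{equation}\label{k}
k_1+k_2\gtrsim\phi R^{-2},\qquad|(R\partial_t)^ak_i|\lesssim\phi_0^{a/2}\phi R^{-2}.
\end{equation}
With $\tilde x=x-Ze_3$ and $\tilde v=v-\dot Ze_3$, define
$$\Phi^\flat=-\ddot Z\tilde x_3-\frac12\sum_ik_i\tilde x_i^2,\qquad
f^\flat=S^{-16}\iota^{-3}\chi\left(\sum_i\frac{\tilde x_i^2}{s_i^2}+\frac{(s_i\tilde v_i-\dot s_i\tilde x_i)^2}{\iota^2}\right).$$
The sum is the Ermakov-Lewis invariant \cite{Lew}, and differentiation shows that it is conserved. So $f^\flat$ is transported by $E^\flat=-\nabla\Phi^\flat$. Its density is $S^{-16}(s_1s_2s_3)^{-1}$ times a fixed smooth function of $(\tilde x_i/s_i)_i$.

Let $z_*$ be a large power of $g$, to be fixed later. Set $I=\{|Z|\leq z_*\}$, $I'=\{|Z|\leq10z_*\}$ and $\tau=R/S$.

\subsection{The field of the slow particles}
Choose points $z_j$ covering $|z|\leq10z_*$ with $z_{j+1}-z_j=L(z_j)$. There are $O(n\ln g)$ of them. Let $Z(t_j)=z_j$, and let a subscript $j$ denote evaluation at $z_j$. For $t\in I'$ put
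$$r_j=R_j+|t-t_j|,\qquad l_j=L_j+|t-t_j|,\qquad\mcT_j=\{|x_\perp|\leq Cr_j,\ |z-z_j|\leq Cl_j\}.$$
On $\mcT_j$ we use the derivatives
$$D=\left(\tau(t)\partial_t,\ r_jS^{-2}\partial_{x_\perp},\ l_jS^{-1}\partial_z\right),$$
with the coefficients placed outside in $D^\beta$. For $\alpha=1/100$ define
$$\|\Phi\|_k=\sup_j\phi_j^{-1}\sup_{\mcT_j}\sum_{|\beta|\leq k}\left(|D^\beta\Phi|+r_j|\nabla D^\beta\Phi|+r_j^2|\nabla^2D^\beta\Phi|+r_j^{2+\alpha}[\nabla^2D^\beta\Phi]_\alpha\right).$$

A \emph{family of bursts} $F=(F_j)$ consists of smooth solutions of free transport. For $|s-t_j|\leq R_j$ we require $F_j(s,y,v)$ to be supported in $|y_\perp|\lesssim R_j$, $|y_3-z_j|\lesssim L_j$, $|v|\leq\frac32$. Let $|F|_k$ be the supremum, over these sets, of $R_j^2/\phi_j$ times the derivatives of $F_j$ of order at most $k$ with respect to
\begin{equation}\label{unit}
R_jS^{-1}\partial_s,\quad R_jS^{-2}\partial_{y_\perp},\quad L_jS^{-1}\partial_{y_3},\quad S^{-2}\partial_{v_\perp},\quad S^{-1}\partial_{v_3}.
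\end{equation}
Given $\Phi$, transport $F_j(s)$ by $-\nabla\Phi$ from time $s$. Average the result over $s$ with a smooth probability density of scale $R_j$ on $|s-t_j|\leq R_j$. Call the average $f_j$, and let $\mcP(F,\Phi)$ be the potential of $\sum_jf_j$.

\begin{lemma}\label{Ldrive}
If $\|\Phi\|_k\leq S$, then $\|\mcP(F,\Phi)\|_k\lesssim S^{1/10}|F|_{k+1}$. If $\|\Phi\|_{k+1},\|\Phi'\|_{k+1}\leq S$, then
$$\|\mcP(F,\Phi)-\mcP(F,\Phi')\|_k\lesssim S^{-7}|F|_{k+2}\|\Phi-\Phi'\|_k.$$
\end{lemma}

\begin{proof}
\textbf{Step 1:} The density of one burst.

For $|u|\leq3$ put $y=x-(t-s)u$. Write the characteristic from $(s,y)$ to $(t,x)$ as the straight chord plus $\xi$. Then $\xi$ vanishes at both ends, and $\ddot\xi=-\nabla\Phi$. On $\mcT_j$ we have
$$\int\left(|\nabla\Phi|+r_j|\nabla^2\Phi|\right)dt\lesssim\delta:=\phi_0\|\Phi\|_k\ln g\ll S^{-2}.$$
So $\xi$ exists by contraction, with $|\xi(t')|\lesssim\delta r_j(t')$, and $\omega:=\dot\xi(s)$ is $O(\delta)$. A change of variables gives the density
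\begin{equation}\label{chord}
\int F_j(s,y,u+\omega)\det\left(I+(t-s)\partial_x\omega|_y\right)du.
\end{equation}

We apply $D$ to \eqref{chord} as follows.
\begin{itemize}
\item For $\partial_{x_\perp}$, integrate in $y_\perp$ if $|t-s|\geq R_j$, and in $u_\perp$ otherwise.
\item For $\partial_z$, integrate in $y_3$ if $|t-s|\geq L_j$, and in $u_3$ otherwise.
\item For $\partial_t$, keep these variables and $s$ fixed if $r_j(t)\geq SR(t)$. Otherwise $R$ is comparable to $R_j$ between $s$ and $t$. In that case write $\partial_t=(\partial_t+\partial_s)-\partial_s$, and move the last derivative onto the averaging density.
\end{itemize}
In each case, the chord varies at every intermediate time by a bounded combination of the fields $D$. Likewise, $(s,y,u)$ varies by a bounded combination of \eqref{unit}.

Differentiate the integral equation for $\xi$. The highest derivative of $\xi$ always appears under the same contraction. The lower derivatives are $O(\delta r_j)$, which is less than $r_jS^{-2}$, so they too are combinations of the fields $D$. By induction, up to $k$ variations of $\xi/r_j$, of $\omega$, and of $(t-s)\partial_x\omega$ are $O(\delta)$. The last of these uses $\nabla^2D^k\Phi$.

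Differences in $x$ are estimated in the same way, with a factor $S^{2\alpha}$ in the H\"older seminorm. The range of $u$ in \eqref{chord} has measure $O(R_j^2L_j/(r_j^2l_j))$. Hence the density $\rho_j$ of $f_j$ is supported in $\mcT_j$, and for $|\beta|\leq k$
\begin{equation}\label{rhoj}
|D^\beta\rho_j|+r_j^\alpha[D^\beta\rho_j]_\alpha\lesssim S^{2\alpha}|F|_{k+1}\frac{\phi_0}{r_j^2l_j}.
\end{equation}
Differentiation along the segment from $\Phi$ to $\Phi'$ is one more variation. In the units \eqref{unit} it has size $O(S^2\phi_0\ln g\,\|\Phi-\Phi'\|_k)$. So the difference of the two densities obeys \eqref{rhoj} with this extra factor and one more derivative of $F$.

\textbf{Step 2:} Summation.

Let $(t,x)\in\mcT_j$, and put $\delta_i=l_i+|x-z_ie_3|$. We have $|t_i-t_j|\leq|z_i-z_j|/V_0$ and $|L_i-L_j|\leq|z_i-z_j|/n$. It follows that $\delta_i\gtrsim l_j+|z_i-z_j|$.

If $\delta_i\gg l_i$, put the spatial derivatives on the Coulomb kernel. If $\delta_i\lesssim l_i$, then $l_i\gtrsim l_j$ and $r_i\gtrsim r_j$. Indeed, either $|t-t_i|\geq L_i$, so that $r_i\sim l_i$, or else $|i-j|\lesssim1$. In this case put $D^\beta$ on $\rho_i$, and use \eqref{rhoj} and Lemma \ref{A1}.

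Either way, burst $i$ contributes at most $CS^{2\alpha}|F|_{k+1}\phi_0\delta_i^{-1}\ln g$ to the inner sum in the norm. Finally,
$$\sum_i\frac{\phi_0}{\delta_i}\lesssim\int_{|z|\leq11z_*}\frac{\phi_0\,dz}{L(z)(L_j+|z-z_j|)}\lesssim\phi_j\ln g.$$
Both assertions follow.
\end{proof}

The density $\rho^\flat$ satisfies \eqref{rhoj}, with $|F|_{k+1}$ replaced by $1$, for the index $j$ nearest to the current time. So $\|\Phi[\rho^\flat]\|_k\lesssim S^{1/10}$. Suppose that $|F|_{k+2}\lesssim1$ and $\|W\|_{k+1}\leq1$. By Lemma \ref{Ldrive}, the equation
\begin{equation}\label{self}
\Phi=\mcP(F,\Phi)+\Phi[\rho^\flat]+W
\end{equation}
is a contraction in $\|\cdot\|_k$ on the ball $\|\Phi\|_{k+1}\leq S$. It remains to choose $F\geq0$ so that its solution is close to $\Phi^\flat$ on the payload.

\subsection{Synthesis of the prescribed field}
Fix a smooth probability density $m(v)$, invariant under rotations about $e_3$ and supported in $\frac12\leq|v_\perp|\leq1$, $|v_3|\leq1$. Let $\hat n(v)\in\R^2$ be the unit normal to $v_\perp$. A free line with such a velocity meets the surface $z=Z(t)$ exactly once, at a point $(x^0,z^0)\in\R^2\times\R$. We split any function of lines into bursts by a partition of unity in $z^0$ at scale $L$.

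With all coefficients evaluated at $z^0$, put
$$\psi^B=-\chi(x^0/R)\left[\frac{k_1+k_2}2(x^0\cdot\hat n)^2+\frac{k_1-k_2}4\left((x_1^0)^2-(x_2^0)^2\right)\right],$$
$$F^B=m(v)\,\chi\Big(\frac{z^0}{4z_*}\Big)\left(-\Delta_{x^0}\psi^B+C\phi R^{-2}\varsigma(|x^0|/R)\right).$$
Here $\varsigma\geq0$ is smooth, is supported in $(\frac12,3)$, and equals $1$ on $[1,2]$. For large $C$, \eqref{k} gives $F^B\geq0$ and $|F^B|_k\lesssim1$. It also gives
\begin{equation}\label{pos}
F^B\gtrsim m(v)\phi R^{-2}\qquad\text{for }|x^0|\leq R/2,\ |z^0|\leq4z_*.
\end{equation}

\begin{lemma}\label{Lback}
Consider the region $|x_\perp|\leq R/10$, $|z-Z|\leq L/10$, $|Z|\leq3z_*$. There, up to a function of $t$,
$$\mcP(F^B,0)=-\tfrac12\left(k_1(z)x_1^2+k_2(z)x_2^2\right)+O(\phi S^{-5}).$$
The error bound persists under any number of derivatives $R\partial_t$, $R\partial_{x_\perp}$, $L\partial_z$.
\end{lemma}

\begin{proof}
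By the summation in Lemma \ref{Ldrive}, all these derivatives of $\mcP(F^B,0)$ are $O(\phi\ln^2g)$. By interpolation, it suffices to bound the undifferentiated error by $C\phi S^{-6}\ln^2g$.

Let $N=S^6$, and split $F^B$ by a smooth cutoff $\theta(z^0)$ of scale $NL$ about the point considered. The distant part has gradient $O(\phi\ln g/(NL))$, which is acceptable. In the near part we may set $v_3=0$. This moves particles by $O(NR)$ in a variable of scale $L$, and $NR/L\leq S^{-6}$.

The density of the near part is now
$$\theta\rho_{\rm st}-\Delta_\perp(\theta U)=\theta\rho_{\rm st}-\Delta(\theta U)+\partial_z^2(\theta U).$$
Here $\rho_{\rm st}=C\phi R^{-2}\varsigma(|x_\perp|/R)$ is static, and $U=U_1+U_2$. The function $U_1$ is the velocity average of the freely transported $\psi^B$. The function $U_2$ is the planar potential of the moving rings minus that of $\rho_{\rm st}$.

Both are supported in $|x_\perp|\lesssim NR$. For $U_2$ this holds because the two densities are radial and have equal line density. A ring has constant interior potential, so $U_2=0$ in the region of the lemma. There $U_1=-\frac12(k_1x_1^2+k_2x_2^2)$, because $x^0\cdot\hat n=x_\perp\cdot\hat n$ and the second polynomial in $\psi^B$ is harmonic.

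The term $\partial_z^2(\theta U)$ has line density $O(\phi\ln g\,(NR/L)^2)$, which is negligible. The potential of $\theta\rho_{\rm st}$ is axisymmetric, harmonic near the axis, and smooth in $z$ at scale $NL$. Its oscillation in the region is therefore $O(\phi\ln g/N)$.
\end{proof}

Let $\mcW$ be the region $|x_\perp|\leq CRS^{-2}$, $|z-Z|\leq CL/S$, $|Z|\leq3z_*$. It contains the payload with room to spare. On $\mcW$ define
$$\langle\Psi\rangle_k=\sup\,\phi^{-1}S^4\sum_{|\beta|\leq k}|D^\beta\Psi|,$$
using the nearest index $j$ in $D$. Then $\langle\Psi\rangle_k\lesssim S^4\|\Psi\|_k$.

\begin{lemma}\label{Lsynth}
For each $\Psi$ supported in $\mcW$ there is a signed family of bursts $F^\Psi$, linear in $\Psi$ and supported in $|x^0|\lesssim R/S$, such that
$$|F^\Psi|\lesssim m(v)\phi R^{-2}\langle\Psi\rangle_6,\qquad|F^\Psi|_k\lesssim\langle\Psi\rangle_{k+6},\qquad
\langle\mcP(F^\Psi,0)-\Psi\rangle_k\lesssim S^{-1}\langle\Psi\rangle_{k+6}.$$
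\end{lemma}

\begin{proof}
Fourier inversion in $x_\perp$, in polar coordinates, gives the plane wave decomposition
$$\Psi(t,x)=\int m(v)\,h(t,z,\hat n,x_\perp\cdot\hat n)\,dv.$$
In the scaled variables, $h$ loses at most three derivatives. Cut $h$ off in its last argument at a large multiple of $RS^{-2}$. The identity still holds on $\mcW$.

The line through $(t,x,v)$ is closest to the axis at time $t_*=t-x_\perp\cdot v_\perp/|v_\perp|^2$ and height $z'=z-v_3(t-t_*)$. The function
$$\psi=m(v)\,h(t_*,z',\hat n,x_\perp\cdot\hat n)$$
solves free transport. Put $F^\Psi=-\Delta_x\psi$. Its potential is exactly $\int\psi\,dv$, and the first two bounds follow by differentiation. On $\mcW$ we have $|t_*-t|+|z'-z|\lesssim RS^{-2}$, while $h$ varies on the scales $R/S$ and $L/S$ in these variables. This gives the last bound.
\end{proof}

Solve \eqref{self} with $F=F^B$. Let $\Psi$ be $\Phi^\flat-\Phi$ minus its value at $(t,Z(t)e_3)$. On $\mcW$, each of the following is $O(\phi S^{-5}\ln g)$, together with its derivatives $D^\beta$:
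\begin{itemize}
\item the term $\ddot Z\tilde x_3$, since $|\ddot Z|\lesssim g^2/n$ and $L\sim1$ on its support;
\item the terms $k_3\tilde x_3^2$ and $(k_i(t)-k_i(z))x_i^2$, by the definitions and \eqref{k};
\item the potential $\Phi[\rho^\flat]$, since the payload has line density $O(S^{-16}/s_3)$;
\item the error in Lemma \ref{Lback};
\item the difference $\mcP(F^B,\Phi)-\mcP(F^B,0)$, by Lemma \ref{Ldrive};
\item the potential $W$, since $\|W\|_k\lesssim\Gamma a$ once $\Gamma$ is large.
\end{itemize}
Hence $\langle\Psi\rangle_k\lesssim S^{-1}\ln g$.

Cut $\Psi$ off inside $\mcW$, add $F^\Psi$ to $F$, and solve \eqref{self} again. By Lemma \ref{Ldrive}, $\Phi$ changes by $\mcP(F^\Psi,0)$ up to an error of norm $O(S^{-6}|F^\Psi|_{k+2})$. On a slightly smaller region, the new error therefore satisfies
\begin{equation}\label{iterate}
\langle\Psi_{\rm new}\rangle_k\lesssim S^{-1}\langle\Psi\rangle_{k+8}.
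\end{equation}
Start with enough derivatives, and repeat this a number of times that depends only on $M$ and $\eps$. The corrections sum to $O(S^{-1}\ln g)$, so \eqref{pos} gives $F\geq0$. We obtain $\nabla(\Phi-\Phi^\flat)=O(g^{-M-1})$, with as many derivatives as we wish. This holds for $|Z|\leq2z_*$ on a fixed enlargement of the support of the payload. Set $f^d=\sum_jf_j$.

\subsection{Proofs of Lemmas \ref{Lchannel} and \ref{Lcrude}}

\begin{proof}[Proof of Lemma \ref{Lchannel}]
We have just proved (a). All scales are powers of $g$ that do not depend on $M$. So the bounds on $\bar f$ in (b) follow from Lemma \ref{Ldrive} and its proof. To compare $\bar\rho$ with $\bar\rho_0$, first perform the iteration for $W=0$. Then insert $W$ and continue it. By \eqref{iterate}, the further corrections sum to a constant multiple of the error at that moment. This proves the rest of (b).

The derivative of the flow is polynomially bounded on each $\mcT_j$, since $\int r_j|\nabla^2\Phi|\,dt$ is small there. The invariant defining $f^\flat$ gives a polynomial bound for the flow of $E^\flat$. For large $C_1$, both bounds survive the perturbation $e$ and the error in (a).

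The slow particles change velocity by $O(S\phi_0\ln g)$. At $t_\pm$ we have $|\dot s_i|+\iota/s_i\ll1/g$, while $\dot Z$ equals $V_0$ at $t_-$ and $g$ at $t_+$. The mass of $f^d$ lies between $c\phi_0n$ and $C\phi_0n\ln g$, where $\phi_0n=g^2S^4$. The mass of $f^\flat$ is of order $S^{-16}$. This proves (c).

For (d), we show that outside $I$
\begin{equation}\label{late}
\|\rho(t)\|_\infty\leq g^{C_0}|t|^{-3},
\end{equation}
with $C_0\geq10$ independent of the exponent of $z_*$. Let $t_j'$ be the point of $I$ nearest to $t_j$. Burst $j$ has distribution at most $g^CR_j^{-3}$ and bounded speeds. At time $t_j'$ it has diameter at most $g^CR_j$.

Lemma \ref{Lfree} applies from $t_j'$. Indeed, $I$ contributes $O(S\phi_0\ln g)$ to its integral, and \eqref{ends} contributes $O(gt_+^{-1/2})$. The burst therefore has density at most $g^C(R_j+|t-t_j'|)^{-3}$. Since $|t_j'|\leq g^CR_j$, this is at most $g^C|t|^{-3}$. There are $O(n\ln g)$ bursts.

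The payload has distribution at most $g^C$. At $t_\pm$ it satisfies $|x-tv|\leq g^C$, because $|s_i-t\dot s_i|\leq g^C\ln(2+|t|)$. Extend its characteristics freely back to time $0$ and apply Lemma \ref{Lfree}. This proves \eqref{late}.

Now fix $z_*=g^{3C_0+2}$, so that $t_+\geq g^{3C_0}$, and then fix $C_1$. We have $\|\nabla\rho\|_\infty\leq\Gamma^C|t|$. So \eqref{late} and Lemma \ref{A1} give (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lcrude}]
Take $\eps=1/20$, $W=0$, and $M$ fixed and large. Perform the construction with $\Phi[\rho^\flat]$ omitted from \eqref{self}. This gives $F\geq0$ and $\bar\Phi=\mcP(F,\bar\Phi)$.

Suppose that $\|\Phi-\bar\Phi\|_2\leq\Gamma^{-6}$ and $\|\Phi\|_3\leq S$. Let $\rho_\Phi$ be the density of $f^\flat(t_-)$ transported by $-\nabla\Phi$. For $|Z|\leq2z_*$ this flow stays close to that of $E^\flat$, so its first derivative is at most $\Gamma^C$. The higher derivatives solve the same linearized equation with lower-order sources, so they obey bounds of the same form.

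Let $\theta(t)=\chi(Z(t)/z_*)$. Then $\theta\Phi[\rho_\Phi]$ is bounded by $\Gamma^C$ in $\|\cdot\|_3$. As a function of $\Phi$, it is $\Gamma^C$-Lipschitz in $\|\cdot\|_2$. For a large absolute constant $C_2$, Lemma \ref{Ldrive} shows that
$$\Phi\mapsto\mcP(F,\Phi)+g^{-C_2}\theta\,\Phi[\rho_\Phi]$$
is a contraction of this set. Its fixed point gives an exact solution of \eqref{VP} on $I$, with the payload multiplied by $g^{-C_2}$.

The proofs of (c) and (d) apply to this solution. A continuity argument then gives \eqref{ends} for all $t\notin I$, so the solution is dispersive. Finally, divide velocities by $g^\eps$, normalize the mass, and put $G=g^{1-\eps}$.
\end{proof}

\appendix
\section{External Lemmas}

The first lemma collects standard potential estimates; see \cite{GT,Rein}.

\begin{lemma}\label{A1}
For $0<\alpha<1$ and $0<r\leq R$, the field $E=\mcE[\rho]$ satisfies $[\nabla E]_\alpha\lesssim[\rho]_\alpha$ and
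$$\|E\|_\infty\lesssim R\|\rho\|_\infty+R^{-2}\|\rho\|_1,\qquad
\|\nabla E\|_\infty\lesssim r^\alpha[\rho]_\alpha+\Big(1+\ln\frac Rr\Big)\|\rho\|_\infty+R^{-3}\|\rho\|_1.$$
\end{lemma}

The next two results are usually stated without an external force. Their proofs are unchanged by one that is continuous in $t$ and bounded in $C^2_x$ near the supports.

\begin{lemma}[see \cite{Rein}]\label{A2}
Nonnegative data in $C^1_c$ launch unique classical solutions, which continue as long as the density is bounded. On a compact interval of existence, perturb the data and the external force by amounts that tend to zero uniformly. Assume that their supports and their $C^1$ and $C^2_x$ norms, respectively, stay bounded. Then the solutions stay bounded in $C^1$, and their fields and flows converge in $C^1$.
\end{lemma}

\begin{lemma}[\cite{Loeper}]\label{A3}
For a given nonnegative datum of finite mass, there is at most one weak solution on a compact time interval whose spatial density is bounded.
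\end{lemma}

\end{document}
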